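\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\W}{\mathrm W}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
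\newcommand{\dist}{\operatorname{dist}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\der}{\mathrm{der}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Formal Degrees and Base Change]{Formal Degrees and Base Change:\\ the Totally Wild Dyadic Case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a local trace formula attached to two Galois involutions of a reductive $p$-adic group, and deduce that formal degrees obey Dirichlet's biquadratic class number relation. Assuming the local Langlands correspondence with its expected character identities and normalization of intertwining operators, we then prove the formal degree conjecture for all totally wildly ramified supercuspidal parameters of all quasi-split groups over $2$-adic fields, including $\mathrm E_8$.
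\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $F$ be a finite extension of $\QQ_p$, let $\bG$ be a quasi-split connected reductive group over $F$, and let $\bA$ be its maximal split central torus. The formal degree of a discrete series $\pi$ of $\bG(F)$ is defined, using any unit vector $v$, by
\[
d(\pi)^{-1}=\int_{\bG(F)/\bA(F)}|(\pi(g)v,v)|^2\,dg .
\]
Hiraga, Ichino and Ikeda \cite{HII} predicted that, for a canonical measure,
\begin{equation}\label{HII}
d(\pi)=\frac{\dim\rho_\pi}{|\cS^\natural_\varphi|}\,|\gamma(0,\Ad\circ\varphi,\psi)|.
\end{equation}
Here $(\varphi,\rho_\pi)$ is the refined Langlands parameter of $\pi$, and $\cS_\varphi^\natural$ is the centralizer of $\varphi$ in the dual group of $\bG/\bA$.

Work on \eqref{HII} has mostly followed three routes.
\begin{itemize}
\item One computes both sides from an explicit construction. This treats unipotent representations \cite{FOS}, principal series \cite{Ricci}, and tame regular and non-singular supercuspidals \cite{Schwein,Ohara}.
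\item One transfers to a group for which the formula is known. Beuzart-Plessis \cite{BP21,BP25} handled classical groups in this way, and Takanashi \cite{Tak} deduced the case of $\mathrm G_2$ from the character identities for triality.
\item One compares $\pi$ with its cuspidal support. Wang \cite{Wang} did this for generic $\pi$ and maximal Levi subgroups, assuming the local Langlands correspondence.
\end{itemize}
The third route takes the supercuspidal case as its input. For wildly ramified supercuspidals of $\mathrm F_4,\mathrm E_6,\mathrm E_7,\mathrm E_8$, the first two give no general method for supplying that input.

This paper gives a method which uses neither a construction of $\pi$ nor the type of $\bG$. Call a discrete parameter \emph{totally wild} if it is trivial on $\SL_2(\CC)$ and the wild inertia group has the same image as $\W_F$ in $\operatorname{Aut}(\hg_\der)$. Our main result (Theorem \ref{main}) is the following.

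\begin{theorem*}
Let $p=2$. Assume the local Langlands correspondence with the properties {\rm(H1)--(H5)} of \S\ref{hyp}. Then \eqref{HII} holds for every quasi-split $\bG$, every totally wild parameter $\varphi$ of $\bG$, and every $\pi$ in the packet of $\varphi$.
\end{theorem*}

The hypotheses are standard conjectures: the endoscopic and quadratic base change character identities, Langlands' formula for the $\mu$-function, and one case of the local intertwining relation. None of them mentions formal degrees. They are open for general groups, so the theorem is conditional. It also falls short of the whole conjecture. Every parameter with finite image becomes a totally wild parameter of a Levi subgroup over a tame extension of $F$, but we cannot descend \eqref{HII} along that extension, and we do not treat odd $p$.

The starting point is that $\gamma$-factors are inductive. So if $L/F$ is biquadratic, with quadratic subfields $E_1,E_2,E_3$, then \eqref{HII} predicts for singleton packets the relation
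\begin{equation}\label{Dirichlet}
d(\pi)^2\,d(\pi_L)=d(\pi_{E_1})\,d(\pi_{E_2})\,d(\pi_{E_3})
\end{equation}
between $\pi$ and its base changes. We prove this unconditionally, for every $p$ (Corollary \ref{classnumber}). It comes from a trace formula (Theorem \ref{trace}) which expresses $d(\pi)^2/d(\pi_{E_3})$ and $d(\pi_{E_1})d(\pi_{E_2})/d(\pi_L)$ as the same integral of a character.

A non-cyclic $2$-group has a quotient $(\ZZ/2)^2$, so \eqref{Dirichlet} suggests an induction on the ramification. The difficulty is that for general packets the relation is obtained only after summing over all parameters with the same restriction to $E_3$. To separate the terms, we stabilize the integral and prove that formal degrees are squared by unramified quadratic base change. One sum then yields infinitely many power sums.

Relations between induced characters are the classical tool for local constants, and Chai and Yu \cite{CY} used them for conductors of tori. Our trace formula is modelled on those of Beuzart-Plessis for Galois pairs \cite{BP18} and of Beuzart-Plessis and Wan \cite{BW}. Theirs integrate over a subgroup or a coset and compute multiplicities; ours integrates over a conjugacy class of involutions.

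Notation is fixed in \S\ref{prelim}, and \S\ref{measures} compares measures on pairs of involutions. The harmonic analysis, which is unconditional, is in \S\ref{tools}. In \S\ref{parameters} we state the hypotheses and apply the trace formula to packets. The main theorem is proved in \S\ref{mainsection} and illustrated for $\mathrm E_8$ in \S\ref{E8}.

\section{Preliminaries}\label{prelim}
\subsection{General notations}\label{notations}
The prime $p$ is arbitrary until \S\ref{final}.
\begin{itemize}
\item $\Gamma_F$, $\W_F$, $\mathrm I_F$ are the Galois, Weil and inertia groups of $F$, and $q$ is the order of its residue field. We fix a nontrivial character $\psi$ of $F$. Over a finite extension $K$ we always use $\psi_K=\psi\circ\tr_{K/F}$.
\item $\bG$ carries an $F$-pinning, with maximal torus $\bT_0$ and absolute Weyl group $W$. The pinning and $\psi_K$ give a Whittaker datum over each $K$. We put $D_G(t)=\prod_\alpha(1-\alpha(t))$, the product being over all roots, and write $2\rho_G$ for the sum of the positive roots.
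\item For $w\in Z^1(\Gamma_F,W)$, let $\bT_w$ be the twist of $\bT_0$ by $w$. It has admissible $F$-embeddings into $\bG$, whose $\bG(F)$-classes are indexed by the kernel of $H^1(F,\bT_w)\to H^1(F,\bG)$. If $\bT_w$ is anisotropic, this map is onto and $H^2(F,\bT_w)=0$. Also $|H^1(F,\bG)|=|\pi_0(Z(\widehat G)^{\Gamma_F})|$. See \cite{Kot82,Kot86}. ``Simply connected'' includes semisimple.
\item Let $E/F$ be quadratic, with involution $\theta$ and character $\eta$. For an $F$-torus $\bT$, let $\bT^-$ be its twist by $\eta$, so that $\bT^-(F)=\{t\in\bT(E):t\theta(t)=1\}$. Such a $t$ defines a class $[t]\in H^1(F,\bT)$.
\end{itemize}
Suppose that $\bT$ is a maximal torus of $\bG$. For a symmetric root $\alpha$, let $\eta_\alpha$ be the character of the quadratic extension $F_\alpha/F_{\pm\alpha}$. The root $\alpha$ maps $\bT$, over $F_{\pm\alpha}$, to the norm one torus of this extension. It thus sends $[t]$ to a class $n_\alpha(t)\in F_{\pm\alpha}^\times/N F_\alpha^\times$. The Kottwitz sign of the inner form of $\bG$ defined by $[t]$ is
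\begin{equation}\label{sign}
e_G(t)=\langle[t],2\rho_G(-1)\rangle=\prod_{\alpha}\eta_\alpha(n_\alpha(t)),
\end{equation}
where $\alpha$ runs over the Galois orbits of symmetric roots (\cite{Kot83}, \cite[\S4]{Kal15}).

\subsection{Harmonic analysis}
Let $E/F$ be quadratic. For $b\in\bG(E)\theta$ with $b^2=1$, the centralizer $\bG_b$ is an inner form of $\bG$; let $e(b)$ be its Kottwitz sign. For strongly regular $c\in\bG(E)\theta$, the element $c^2$ determines a stable class $\cN c$ in $\bG(F)$. Measures are as in \S\ref{measures}.

Let $\Theta$ be a virtual character and $a=1$, or a twisted virtual character and $a$ an involution. Then $\Theta(a\exp X)$ has a local character expansion on $\operatorname{Lie}\bG_a$ \cite{Clo}. If $c_0$ is its constant term and $l$ is the semisimple $F$-rank of $\bG_a$, we put
\[
\Theta\langle a\rangle=(-1)^l\,d(\St_{\bG_a})\,c_0 .
\]
For stable $\Theta$ we clearly have $(\Theta\circ\cN)\langle\theta\rangle=\Theta\langle1\rangle$.

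\begin{fact}\label{germ}
Let $\pi$ be irreducible, unitary and supercuspidal. Then $\Theta_\pi\langle1\rangle=d(\pi)$. If $\bG(E)$ has compact center and $\pi$ extends to a representation $\tilde\pi$ of $\bG(E)\rtimes\langle\theta\rangle$, then
\[
\int_{\bG(F)\backslash\bG(E)}\tilde\pi(x^{-1}\theta x)\,dx=\frac{\Theta_{\tilde\pi}\langle\theta\rangle}{d(\pi)}\cdot\mathrm{Id}.
\]
\end{fact}
Indeed, for a matrix coefficient $f$ and a regular elliptic $c$ one has $\int f(x^{-1}cx)\,dx=f(1)\Theta(c)/d(\pi)$. Compare the terms of degree zero as $c\to a$, using Rogawski's value $(-1)^l/d(\St)$ for the Shalika germ of the trivial class \cite{Rog}.

\begin{fact}[Transfer for base change, {\cite[Chapters 2, 3]{Lab}}]\label{transfer}
For $f\in C_c^\infty(\bG(E)\theta)$ there is $f'\in C_c^\infty(\bG(F))$ such that $(\Theta\circ\cN)(f)=\Theta(f')$ for every stable virtual character $\Theta$, and
\[
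\int_{b^2=1}e(b)f(b)\,db=f'(1).
\]
\end{fact}

We also use a variant with a central character. Let $\widetilde\bG\to\bG$ be a $z$-extension whose kernel $\bZ$ is a product of tori $\Res_{K/F}\mathbb G_m$ with $K\supset E$. We call it \emph{adapted} to $E$. The norm $\bZ(E)\to\bZ(F)$ is then onto and $H^1(F,\bZ^-)=0$. So involutions in $\bG(E)\theta$ lift to involutions in $\widetilde\bG(E)\theta$, uniquely up to $\bZ^-(F)$. Both facts hold for $\widetilde\bG$, with $\bZ(F)$ acting by a unitary character $\lambda$, with $\bZ(E)$ acting by $\lambda\circ N$, and with all integrals taken on $\bG$.

\subsection{Parameters and local factors}
All parameters are bounded.
\begin{itemize}
\item $S_\varphi$ is the centralizer of $\varphi$ in $\widehat G$, and $\overline S_\varphi=\pi_0(S_\varphi/Z(\widehat G)^{\Gamma_F})$. A discrete parameter is \emph{supercuspidal} if it is trivial on $\SL_2(\CC)$.
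\item $\varphi_K$ is the restriction of $\varphi$ to a finite extension $K$. An \emph{extension} of $\varphi_K$ is a homomorphism which restricts to $\varphi_K$. Extensions are not taken up to conjugacy.
\item For discrete $\varphi$ we write $\gamma(\varphi)=|\gamma(0,\Ad\circ\varphi,\psi)|$, where $\Ad$ acts on $\hg/Z(\hg)^{\Gamma_F}$.
\end{itemize}
Absolute values of $\gamma$-factors are inductive. Hence, if $L/F$ is biquadratic and $\varphi_L$ is discrete,
\begin{equation}\label{gammaV4}
\gamma(\varphi)^2\gamma(\varphi_L)=\gamma(\varphi_{E_1})\gamma(\varphi_{E_2})\gamma(\varphi_{E_3}).
\end{equation}
If $\Ad\circ\varphi$ has no inertia invariants, then $\gamma(\varphi)$ is the absolute value of an $\varepsilon$-factor, so
\begin{equation}\label{gammaur}
\gamma(\varphi_K)=\gamma(\varphi)^{[K:F]}\qquad\text{for $K/F$ unramified.}
\end{equation}

\section{Haar Measures}\label{measures}
A Chevalley basis gives an invariant top form on $\bG_{\overline F}$, unique up to sign. Its absolute value and the self-dual measure on $F$ define the Haar measure used in \eqref{HII}; see the correction to \cite{HII}. We use this measure on all reductive groups, including tori. It is compatible with restriction of scalars. Conjugacy classes carry the quotient measure.

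We consider two cases together.
\begin{itemize}
\item[(a)] $L=E$ is quadratic over $F$, $\theta_1=\theta_2=\theta$, and $\bG(E)$ has compact center.
\item[(b)] $L/F$ is biquadratic with group generated by $\theta_1,\theta_2$, the field $E$ is the fixed field of $\theta_1\theta_2$, and $\bG$ is simply connected.
\end{itemize}
Put $\Gamma=\Gal(L/F)$, $G=\bG(L)$, $G_1=G^{\theta_1}$ and $C_i=\{b\in G\theta_i:b^2=1\}$. If $\bG$ is simply connected, each $C_i$ is a single $G$-class and $e=1$ on it.

For $b\in C_2$ put $c=\theta_1b$. The \emph{monodromy} of $b$ is $c$ in case (a) and $c^2$ in case (b). Its geometric conjugacy class is defined over $E$ and is inverted by $\Gal(E/F)$. If it is strongly regular, it is therefore represented by some $t\in\bT_w^-(F)$, and we write $b\mapsto t$.

\begin{proposition}\label{Weyl}
If $b\mapsto t\in\bT_w^-(F)$, the centralizer $T_b$ of $b$ in $G_1$ is $\bT_w(F)$, and the centralizer $G_c$ of $c$ in $G$ is $\bT_w(E)$. For $\phi\in L^1(C_2)$,
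\[
\int_{C_2}\phi=\frac1{|W|}\sum_w\int_{\bT_w^-(F)}|D_G(t)|\sum_{b\mapsto t}\int_{T_b\backslash G_1}\phi(h^{-1}bh)\,dh\,dt,
\]
where $b$ runs over $G_1$-orbits. If $\bT_w$ is anisotropic, the number of these orbits is $|H^1(F,\bT_w)|/|H^1(F,\bG)|$.
\end{proposition}
\begin{proof}
Over $\overline F$, the group $\mathbf R=\Res_{L/F}\bG$ is a product of copies of $\bG$ indexed by $\Gamma$. Join each $x\in\Gamma$ by one edge to $x\theta_1$ and by another to $x\theta_2$. This gives a polygon, with two edges in case (a) and four in case (b).

The set $C_1\times C_2$ consists of the $F$-points of a variety $\mathbf X$. A geometric point of $\mathbf X$ attaches an element of $\bG$ to each oriented edge, with inverse elements for opposite orientations, and $\mathbf R$ acts at the vertices. Trivializing all edges but one identifies $\mathbf X$ with $\mathbf R\times^{\bG}\bG$ over $\overline F$. Here $\bG$ acts on itself by conjugation, and the last coordinate is the monodromy. The top forms correspond up to sign. The Galois group reverses the orientation of the polygon exactly outside $\Gamma_E$. This gives the centralizers, and shows that the Jacobian is Weyl's factor $D_G(t)$.

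In case (a) the orbits above $t$ are represented by the elements $\theta j(t)$, where $j$ runs over the classes of admissible $F$-embeddings of $\bT_w$. In case (b) the fiber of $\mathbf X$ above $t$ is a homogeneous space under $\mathbf R$ with commutative stabilizer $\bT_w$. Its Springer class \cite{Spr} lies in $H^2(F,\bT_w)=0$, so it is dominated by an $\mathbf R$-torsor. As $H^1(F,\mathbf R)=1$, it has rational points, and these form $|H^1(F,\bT_w)|$ orbits.
\end{proof}

For an invariant function $\Theta$ on the regular part of $G\theta_1\theta_2$, define
\begin{equation}\label{I}
I(\Theta)=\frac1{|W|}\sum_{\bT_w\text{ anisotropic}}\frac1{\vol\bT_w(F)}\int_{\bT_w^-(F)}|D_G(t)|\sum_{b\mapsto t}e(b)\Theta(\theta_1b)\,dt .
\end{equation}
The orbit count in Proposition \ref{Weyl} is the same in both cases. This gives the following.

\begin{corollary}\label{match}
Let $\bG$ be simply connected and $\Theta$ a stably invariant function on $\bG(E)$. Then $I(\Theta)$ in case {\rm(a)} equals $I(\Theta\circ\cN)$ in case {\rm(b)}, where $\cN$ is the norm for $L/E$.
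\end{corollary}

\section{Tools from Harmonic Analysis}\label{tools}
\subsection{A trace formula for two involutions}
Keep the setting of \S\ref{measures}. Let $V$ be a unitary representation of $G\rtimes\Gamma$ whose restriction to $G$ is supercuspidal of finite length. The integrals
\[
\delta_1=\int_{G_1\backslash G}V(x^{-1}\theta_1x)\,dx,\qquad\delta_2=\int_{C_2}e(b)V(b)\,db
\]
converge weakly, since matrix coefficients have compact support, and they lie in $\operatorname{End}_G(V)$. For $B\in\operatorname{End}_G(V)$ put
\[
\Tr(B)=\sum_\pi d(\pi)\tr\bigl(B\mid\operatorname{Hom}_G(\pi,V)\bigr),
\]
and let $\Theta_B$ be the virtual character $c\mapsto\tr(V(c)B)$ on $G\theta_1\theta_2$.

\begin{theorem}\label{trace}
The integral $I(\Theta_B)$ converges absolutely, and $I(\Theta_B)=\Tr(\delta_1\delta_2B)$.
\end{theorem}
In case (a) we also allow $V$ to be a representation of an adapted $z$-extension on which $\bZ(E)$ acts by $\lambda\circ N$. Then $V(b)$ is defined by lifting the involution $b$, and the proof below is unchanged.

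Choose a smooth unit vector in each $\pi$. Let $P_V$ act on $\pi\otimes\operatorname{Hom}_G(\pi,V)$ as $d(\pi)$ times the orthogonal projection onto that vector, tensored with the identity. By Schur orthogonality, $\int_GV(x)P_VV(x)^{-1}dx=\mathrm{Id}$. Put
\[
f(g)=\tr(V(g)BP_V),\qquad f_c(x)=f(x^{-1}cx).
\]
For a compact open subgroup $U\subset G$, let $f_c^U$ be the left $U$-average of $f_c$.

Let $\cB$ be the building of $G$, let $\cB_1$ be the fixed set of $\theta_1$, and fix $o\in\cB_1$. For regular $c$ put $\ell(c)=1+|\log|D(c)||$, where $D$ is the Weyl discriminant of $G\theta_1\theta_2$ over $F$. If $c=\theta_1b$ and $b\mapsto t$, then $|D(c)|$ is a constant multiple of $|D_G(t)|^2$.

The next lemma is a quantitative form of Harish-Chandra's submersion principle \cite{HC81}.

\begin{lemma}\label{support}
Fix $U$ and a compact subset of $G\theta_1\theta_2$. There is a constant $A$ such that, for regular $c$ in this subset, $f_c^U(x)=0$ whenever $\dist(o,xo)\ge A\ell(c)$. Moreover $\int_Gf_c^U=\Theta_B(c)$.
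\end{lemma}
\begin{proof}
Let $V_c$ be the average of $V(u^{-1}cu)$ over $u\in U$, and let $v,v'$ be smooth vectors. Let $P_0$ be a minimal parabolic subgroup of $G$. By the Cartan decomposition, each $V(x)v$ is fixed by $yU_0y^{-1}$, where $U_0\subset P_0$ is a fixed compact open subgroup and $y$ lies in a fixed compact set.

Consider the map $(u,z)\mapsto u^{-1}cu\cdot yzy^{-1}$ on $U\times U_0$. It is a submersion, because a regular semisimple element centralizes no nonzero nilpotent element. This holds over $\overline F$ as well. By the Nullstellensatz, the largest maximal minor of its differential is bounded below by a constant times a power of $|D(c)|$. By the inverse function theorem, the image of Haar measure is invariant under a congruence subgroup $U_m$ of level $m=O(\ell(c))$.

So $V_cV(x)v$ is fixed by $U_m$ for every $x$. By cuspidality, the $U_m$-average of $V(x)v'$ vanishes once $\dist(o,xo)$ exceeds a constant times $m$. Then $(V_cV(x)v,V(x)v')=0$, which proves the first claim. Finally $V_c$ has finite rank, so $\int_Gf_c^U=\tr(V_cB)=\Theta_B(c)$.
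\end{proof}

Call a function $\beta$ on $G$ \emph{uniform} if it is left invariant under some compact open subgroup $U$. For regular $c$ put
\[
\langle\beta\rangle_c=\int_G\beta f_c^U .
\]
This is also the limit of $\int\beta f_c$ over an exhaustion of $G$ by compact $U$-invariant sets. It is independent of $U$, depends only on the restriction of $\beta$ to $\operatorname{supp}f_c$, and is invariant under left translation of $\beta$ by $G_c$. We have $\langle1\rangle_c=\Theta_B(c)$.

\begin{proof}[Proof of Theorem \ref{trace}]
\emph{Step 1: a partition of unity.} The nearest point projection $\pr:\cB\to\cB_1$ sends $z$ to the midpoint of $z$ and $\theta_1z$. The group $G_1$ acts properly on $\cB_1$. It acts cocompactly, because $G_1\backslash G$ is closed in $C_1$ and the elements of $C_1$ fixing a point of a given closed chamber form a compact set. Choose $\alpha_0\ge0$ in $C_c(\cB_1)$ with $\int_{G_1}\alpha_0(h^{-1}z)\,dh=1$ for all $z$, and put $\alpha(x)=\alpha_0(\pr(xo))$. Let $\mathbf 1_R$ be the characteristic function of $\{x:\dist(xo,\cB_1)\le R\}$. We need two properties.
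\begin{enumerate}
\item The functions $\alpha\mathbf 1_R$ are left invariant under one $U$ independent of $R$. Indeed, if $u$ fixes a neighborhood of $\pr(z)$, then $\dist(uz,\cdot)$ and $\dist(z,\cdot)$ agree there. By convexity they have the same minimum on $\cB_1$, at the same point.
\item There is a compact set $\Omega\subset C_2$ such that $\alpha(x)f(x^{-1}\theta_1bx)\neq0$ implies $b\in\Omega$. Indeed, $\dist(\theta_1xo,bxo)$ is then bounded. So the midpoint of $xo$ and $bxo$, which is fixed by $b$, lies at bounded distance from $\pr(xo)\in\operatorname{supp}\alpha_0$.
\end{enumerate}

\emph{Step 2: passage to the limit.} The function $x\mapsto\int_{C_2}e(b)f(x^{-1}\theta_1bx)\,db$ has compact support on $G_1\backslash G$, and its integral is $\Tr(\delta_1\delta_2B)$. So, for large $R$, Proposition \ref{Weyl} gives
\begin{equation}\label{truncated}
\Tr(\delta_1\delta_2B)=\frac1{|W|}\sum_w\int_{\bT_w^-(F)}|D_G(t)|\sum_{b\mapsto t}e(b)J_R(b)\,dt,
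\end{equation}
where $t$ stays in a compact set and
\[
J_R(b)=\int_{T_b\backslash G}\mathbf 1_Rf_c=\int_{T_b\backslash G_1}\langle\alpha\mathbf 1_R\rangle_{h^{-1}ch}\,dh .
\]
By (1), (2) and Lemma \ref{support}, $J_R(b)$ is independent of $R$ for $R\ge A\ell(c)$.

If $g\in G_c$ and $\mathbf 1_R(x)=\mathbf 1_R(gx)=1$, then $g^{-1}\theta_1(g)$ moves $xo$ by at most $4R$. This confines $g$ to a subset of $T_b\backslash G_c$ of volume $O(R^k)$, where $k$ is the rank of $\bG$. The normalized orbital integrals $|D(c)|^{1/2}\int_{G_c\backslash G}|f_c|$ are bounded (\cite{HC70}; see \cite{Wal12} for twisted spaces). Hence $|D_G(t)J_R(b)|=O(\ell(c)^k)$ uniformly in $R$. This bound is integrable, so we may replace $J_R(b)$ in \eqref{truncated} by its limit $J(b)$.

\emph{Step 3: compact stabilizers.} Fix $b$. Let $\Lambda'\subset G_c$ be a $\theta_1$-stable cocompact lattice in the split part of $G_c$, and let $\Lambda=\Lambda'\cap T_b$. Choose a relatively compact measurable set $Y$ of representatives for $\Lambda\backslash\{h\in G_1:h^{-1}bh\in\Omega\}$. The function $\beta(x)=\int_Y\alpha(h^{-1}x)\,dh$ is uniform, and
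\[
J(b)=\frac{\langle\beta\rangle_c}{\vol(\Lambda\backslash T_b)},\qquad\sum_{\lambda\in\Lambda}\beta(\lambda x)=1\quad(x\in\operatorname{supp}f_c).
\]
If $T_b$ is compact, then $\Lambda=1$ and $J(b)=\Theta_B(c)/\vol(T_b)$. It remains to show that $\langle\beta\rangle_c=0$ when $\Lambda\ne1$.

\emph{Step 4: non-compact stabilizers.} By the flat torus theorem \cite[II.7]{BH}, the group $\Lambda'\rtimes\langle\theta_1\rangle$ acts cocompactly on a flat $\mathbb E\subset\cB$. The lattice $\Lambda$ acts cocompactly on $\mathbb A=\mathbb E\cap\cB_1$, and $\pr$ restricts to the orthogonal projection $\mathbb E\to\mathbb A$. As $\operatorname{supp}f_c$ is compact modulo $\Lambda'$, there is $\varrho$ such that $xo$ is within $\varrho$ of a point $z_x\in\mathbb E$ for each $x\in\operatorname{supp}f_c$. Put $y_x=\pr(z_x)$. It is bounded on $\operatorname{supp}\beta\cap\operatorname{supp}f_c$.

For any $x\in G$, consider $u_x(y)=\frac12\dist(xo,y)^2$ on $\mathbb A$. By the CAT(0) inequality, $u_x(y)-\frac12|y|^2$ is convex. Let $\nabla_x$ be the gradient of the convolution of $u_x$ with a fixed even mollifier. It is a diffeomorphism from $\mathbb A$ onto its vector space of translations. For $x\in\operatorname{supp}f_c$, the convex function $u_x(y)-\frac12|y-y_x|^2$ is at most $\varrho|y|+O_x(1)$, so it is $\varrho$-Lipschitz. Thus
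\begin{equation}\label{gradient}
|\nabla_x(y)-(y-y_x)|\le\varrho .
\end{equation}

Let $\omega$ be a compactly supported top form of integral $1$ on the space of translations. Let $\mathbb P\subset\mathbb A$ be a fundamental parallelepiped for a basis $(\lambda_i)$ of $\Lambda$, and put
\[
\beta'(x)=\int_{\mathbb P}\nabla_x^*\omega .
\]
Any function of the restriction of $u_x$ to a bounded set is uniform in $x$, so $\beta'$ is uniform. We have $\sum_\lambda\beta'(\lambda x)=1$. By \eqref{gradient}, $y_x$ is bounded on $\operatorname{supp}\beta'\cap\operatorname{supp}f_c$. So only finitely many of the products $\beta\cdot\beta'(\lambda\,\cdot)$ are nonzero on $\operatorname{supp}f_c$, and
\[
\langle\beta\rangle_c=\sum_\lambda\langle\beta\cdot\beta'(\lambda\,\cdot)\rangle_c=\sum_\lambda\langle\beta(\lambda^{-1}\cdot)\cdot\beta'\rangle_c=\langle\beta'\rangle_c .
\]
Since $\dim\mathbb A>0$, the form $\omega$ has a primitive. By Stokes' theorem $\beta'=\sum_i(\beta_i-\beta_i(\lambda_i\,\cdot))$, where $\beta_i$ is an integral over a face of $\mathbb P$ and so is uniform. Hence $\langle\beta'\rangle_c=0$.
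\end{proof}

\begin{corollary}\label{classnumber}
Let $\bG$ be simply connected and $L/F$ biquadratic. Let $\pi$, $\pi_{E_i}$ and $\pi_L$ be irreducible supercuspidal representations of $\bG(F)$, $\bG(E_i)$ and $\bG(L)$. Suppose that $\pi$ and the $\pi_{E_i}$ have stable characters, that $\pi_{E_3}$ has twisted character $\pm\Theta_\pi\circ\cN$, and that $\pi_L$ extends to $\bG(L)\rtimes\Gamma$ with twisted characters $\pm\Theta_{\pi_{E_i}}\circ\cN$. Then \eqref{Dirichlet} holds.
\end{corollary}
\begin{proof}
Take $E=E_3$ and $\Theta=\Theta_{\pi_{E_3}}$ in Corollary \ref{match}. By Theorem \ref{trace} and Fact \ref{germ}, the two sides are $d(\pi)^2/d(\pi_{E_3})$ and $\pm d(\pi_{E_1})d(\pi_{E_2})/d(\pi_L)$.
\end{proof}

\subsection{Parabolic subgroups opposite to their conjugates}\label{opposite}
Let $\bG$ be simply connected, $E/F$ quadratic and $G=\bG(E)$. Let $\bP$ be a parabolic subgroup of $\bG_E$ opposite to $\theta\bP$. Then $\bM=\bP\cap\theta\bP$ is defined over $F$. We assume that it is quasi-split with anisotropic center. On $E$-points we write $P=MN$ and $\bar P=\theta P=M\bar N$.

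The involution $\theta$ acts by $-1$ on the lattice $X$ of central $E$-rational cocharacters of $\bM$. So $N_G(M)$ normalizes $M\theta$. Put
\[
W(M)=N_G(M)/M,\qquad\Lambda=\{x(N_{E/F}\varpi_E):x\in X\},
\]
where $\varpi_E$ is a uniformizer. Let $C$ and $C_M$ be the sets of involutions in $G\theta$ and $M\theta$. Multiplication by $\Lambda$ preserves $C_M$ and its measure, as it is conjugation by central elements of $M$.

Let $J_{Q'|Q}(\sigma)$ be the standard intertwining operators, for the measures given by Chevalley bases, and put $J_{P|\bar P}J_{\bar P|P}=\mu(\sigma)^{-1}$. Call a supercuspidal $\sigma$ of $M$ \emph{good} if all $J_{Q'|Q}(\sigma)$ are defined and invertible. For unitary $\sigma$ this means $\mu(\sigma)\ne0$ \cite[\S5.4.2]{Sil}.

Let $\sigma$ be good and unitary, with an extension $\tilde\sigma$ to $M\rtimes\langle\theta\rangle$. For a vector $\phi$ of an induced representation put $(\theta_*\phi)(g)=\tilde\sigma(\theta)\phi(\theta g)$. Let $\Ind\Theta_{\tilde\sigma}$ be the twisted character of $i_P^G\sigma$ with $\theta$ acting by
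\[
A_P=\mu(\sigma)^{1/2}J_{P|\bar P}\,\theta_* .
\]
We have $J_{Q|P}A_P=A_QJ_{Q|P}$. Indeed, both $J_{Q|P}J_{P|\bar P}$ and $J_{Q|\bar Q}J_{\bar Q|\bar P}$ equal $J_{Q|\bar P}$ divided by the rank one $\mu$-functions of the walls separating $P$ from $Q$ \cite[IV.3, V.2]{Wal03}. So $\Ind$ is independent of $P$ and invariant under $W(M)$. We extend it linearly.

Let $U=U_NU_MU_{\bar N}$ be a small $\theta$-stable compact open subgroup, and put $v=\vol(U_N)=\vol(U_{\bar N})$. Call $m\in M$ positive if $mU_Nm^{-1}\subset U_N$ and $m^{-1}U_{\bar N}m\subset U_{\bar N}$. For $h$ in the $U_M$-biinvariant Hecke algebra of $M$ with positive support, define $\iota(h)$ by
\[
\iota(h)(um\bar u)=v^{-2}\delta_P(m)^{1/2}h(m)\qquad(u\in U_N,\ \bar u\in U_{\bar N}),
\]
and by zero elsewhere. This is the usual homomorphism of Hecke algebras \cite[\S\S6--7]{BK}. The map from $U$-invariants onto the $U_M$-invariants of the normalized Jacquet module intertwines $\iota(h)$ with $h$. Its kernel is killed by $\iota(h)$ once $h$ has been translated far enough into the positive cone of $\Lambda$ \cite[\S4.1]{Cas}. By uniform admissibility, one translation works for all irreducible representations and all $i_P^G\sigma$. We then call $h$ \emph{deep}. We regard $h$ and $\iota(h)$ also as functions on $M\theta$ and $G\theta$.

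\begin{lemma}\label{asymptotics}
Let $h$ be deep.
\begin{enumerate}
\item $\int_C\iota(h)=v^{-1}\int_{C_M}h$.
\item For good $\sigma$ one has $(i_P^G\sigma)(\iota(h))=\sum_{n\in W(M)}s_n\circ(n\sigma)(h)\circ p_n$. The operators $s_n,p_n$ are independent of $h$, rational in $\sigma$, and regular at good $\sigma$.
\item $(\Ind\Theta_{\tilde\sigma})(\iota(h))=v^{-1}\mu(\sigma)^{-1/2}\sum_{n\in W(M)}(n\Theta_{\tilde\sigma})(h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The involutions in $NM\bar N\theta$ are the elements $u\,m\theta\,u^{-1}$ with $u\in N$ and $m\theta\in C_M$. Over $\overline F$ this set is the big cell of $\bG$, so its measure is $\delta_P(m)^{-1/2}du\,dm$.

(2) For $\xi\in\sigma^{U_M}$, let $j(\xi)\in(i_{\bar P}^G\sigma)^U$ have support $\bar PU$ and value $\xi$ at $1$. For positive $m$, the $U_N$-average of $m\cdot j(\xi)$ is $\delta_P(m)^{1/2}j(\sigma(m)\xi)$. So $j$ intertwines $h$ with $\iota(h)$. Put $s_1=v^{-1}J_{P|\bar P}\,j$, and let $p_1$ be evaluation at $1$. Then $p_1s_1=\mathrm{Id}$. Define $s_n,p_n$ in the same way through the standard isomorphism $i_P^G\sigma\simeq i_P^G(n\sigma)$.

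For $\sigma$ in general position, the $p_n$ identify the Jacquet module with $\bigoplus_nn\sigma$, and the summands have distinct characters of $\Lambda$. So $(s_n)$ is an equivariant section of $(p_n)$, and the formula follows. It extends to all good $\sigma$ by rationality.

(3) By $W(M)$-invariance it suffices to compute the term $n=1$:
\[
p_1A_Ps_1=v^{-1}\mu(\sigma)^{1/2}p_1J_{P|\bar P}J_{\bar P|P}\,\theta_*j=v^{-1}\mu(\sigma)^{-1/2}\tilde\sigma(\theta).\qedhere
\]
\end{proof}

Finally, choose a character $\omega$ of $E^\times$ extending $\eta$. Let $2\rho_P$ be the determinant of $\bM$ on $\operatorname{Lie}N$, and put $\omega_P(m)=\omega_P(m\theta)=\omega(2\rho_P(m))$. This is a $\theta$-invariant character of $M$. For a maximal $F$-torus $\bT\subset\bM$ and $t\in\bT^-(F)$ we have $\omega_P(t)=\langle[t],2\rho_P(-1)\rangle$. Since $2\rho_G(-1)=1$ in the adjoint group $\widehat G$, formula \eqref{sign} gives
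\begin{equation}\label{omegaP}
\omega_P(b)=e(\bM_b)\qquad(b\in C_M).
\end{equation}
The $\chi$-data $\omega\circ N_{F_\alpha/E}$ on the roots of $N$ define an embedding $\xi_P:{}^LM\to{}^LG$ \cite[\S2.6]{LS}. Over $\W_E$ it is the standard embedding twisted by the parameter of $\omega_P$.

\section{Parameters}\label{parameters}
\subsection{Working hypotheses}\label{hyp}
From now on we assume the following for quasi-split groups over all finite extensions of $F$.
\begin{itemize}
\item[(H1)] \emph{Packets.} The tempered dual is partitioned into packets $\Pi_\varphi$, and the Whittaker datum gives a bijection $\pi\mapsto\rho_\pi$ from $\Pi_\varphi$ to $\operatorname{Irr}(\overline S_\varphi)$. Discrete series correspond to discrete parameters, and supercuspidal parameters have supercuspidal packets. The character $S\Theta_\varphi=\sum_\pi\dim\rho_\pi\,\Theta_\pi$ is stable. It is compatible with parabolic induction, central characters, character twists, and pullback along homomorphisms with abelian kernel and cokernel.
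\item[(H2)] \emph{The $\mu$-function.} For a discrete series $\sigma$ of a Levi subgroup, $\mu(\sigma)=|\gamma(0,\widehat{\mathfrak n}\circ\varphi_\sigma,\psi)|^2$.
\item[(H3)] \emph{Endoscopy.} Let $\varphi$ be discrete and $\kappa\in S_\varphi$. Let $\bH$ be the associated endoscopic group, and $\tilde\varphi$ the parameter obtained from $\varphi$ and a $z$-pair. Then
\[
\sum_{\pi\in\Pi_\varphi}\tr\rho_\pi(\kappa)\,\Theta_\pi(g)=\sum_t\Delta(\tilde t,g)\,|D_H(t)/D_G(g)|^{1/2}\,S\Theta_{\tilde\varphi}(\tilde t).
\]
Here $t$ runs over stable classes of $\bH$, $\tilde t$ is a lift of $t$, and $\Delta$ is the Whittaker normalized transfer factor without $\Delta_{IV}$.
\item[(H4)] \emph{Base change.} (i) For $E/F$ quadratic, $S\Theta_\varphi\circ\cN$ is a combination $\sum a_\pi\Theta_{\tilde\pi}$ of twisted characters of members of $\Pi_{\varphi_E}$, with $|a_\pi|\le\dim\rho_\pi$.

(ii) Let $\bG$ be simply connected, $L/F$ quadratic or biquadratic with group $\Gamma$, and $\varphi$ a parameter with $\varphi_L$ supercuspidal. Let $\Gamma$ act on $S=S_{\varphi_L}$ through $\varphi$. Then $V=\bigoplus_{\pi\in\Pi_{\varphi_L}}\pi\boxtimes\rho_\pi$ extends to $(\bG(L)\times S)\rtimes\Gamma$ with the following property. For $\tau\in\Gamma$ and $s\in S\tau$, let $\Theta^s$ be the function $c\mapsto\tr V(c,s)$ on $\bG(L)\tau$. If $\tau\ne1$ and $s^2=1$, then $s$ defines an extension $\varphi_s$ of $\varphi_L$ to the fixed field of $\tau$, and $\Theta^s=S\Theta_{\varphi_s}\circ\cN$.
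\item[(H5)] \emph{Intertwining relation.} In the setting of \S\ref{opposite}, let $\chi$ be a parameter of $\bM$ such that $\Pi_{\chi_E}\otimes\omega_P$ consists of good supercuspidals. Then $S\Theta_{\xi_P\circ\chi}\circ\cN$ equals $\Ind(\omega_P\cdot S\Theta_\chi\circ\cN)$ up to a constant of modulus one.
\end{itemize}
For (H1) and (H3) see \cite{Kal16}. Hypothesis (H2) is Langlands' conjecture on Plancherel measures; for generic $\sigma$ it follows from \cite{Sha} and the equality of local factors also assumed in \cite{Wang}. Hypothesis (H4) is a case of Kaletha's conjecture \cite{Kal22} for the group $\Res_{L/F}\bG\rtimes\Gamma$. Hypothesis (H5) is a case of Arthur's local intertwining relation \cite[\S7]{Art} for the base change twisted space, with the phase of the normalizing factor left unspecified.

\subsection{The defect}
For a discrete parameter put
\[
\deg(\varphi)=\sum_{\pi\in\Pi_\varphi}\dim\rho_\pi\cdot d(\pi).
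\]
Taking constant terms at $1$ in (H3) gives $\sum_\pi\tr\rho_\pi(\kappa)d(\pi)=0$ for non-central $\kappa$, as in \cite[\S9]{Sha}. Hence
\begin{equation}\label{ratio}
d(\pi)=\dim\rho_\pi\cdot\deg(\varphi)/|\overline S_\varphi| .
\end{equation}
By \eqref{ratio}, (H1) and (H2), the Plancherel formula \cite{Wal03} takes the form
\begin{equation}\label{Plancherel}
f(1)=\int S\Theta_\varphi(f)\,d\nu(\varphi).
\end{equation}
If the center is compact, the atoms of $\nu$ are the discrete parameters, with masses $\deg(\varphi)/|\overline S_\varphi|$.

For supercuspidal $\varphi$, define the \emph{defect}
\[
r(\varphi)=\frac{\deg(\varphi)/d(\St)}{\gamma(\varphi)/\gamma(\varphi_{\St})} .
\]
Up to sign, the numerator is the constant term of $S\Theta_\varphi$ at $1$. The denominator only involves $\hg_\der$. So $r(\varphi)$ does not change when $\bG$ is replaced by the simply connected cover of its derived group. Formula \eqref{HII} is known for the Steinberg representation \cite[\S3.3]{HII}. Thus, if the center is compact,
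\begin{equation}\label{degree}
\deg(\varphi)=r(\varphi)\gamma(\varphi)/|Z(\widehat G)^{\Gamma_F}| .
\end{equation}

\subsection{The trace formula for a packet}
\begin{proposition}\label{spectral}
In the setting of {\rm(H4)(ii)}, in either case {\rm(a)} or {\rm(b)}, let $s\in S\theta_1\theta_2$. Then
\[
I(\Theta^s)=\frac1{\deg(\varphi_L)}\sum_{s_1s_2s=1}\deg(\varphi_{s_1})\deg(\varphi_{s_2}),
\]
where $s_i$ runs over the involutions in $S\theta_i$.
\end{proposition}
\begin{proof}
Let $\pi\in\Pi_{\varphi_L}$ be $\theta_i$-stable. For $c\in G\theta_i$ and $y\in S\theta_i$, the pair $(c,y)$ acts on $\pi\boxtimes\rho_\pi$ as $\tilde\pi(c)\otimes\tilde\rho(y)$. Let $\omega_\pi$ be the real scalar $\int_{C_i}\tilde\pi$. By Schur orthogonality, the coefficient of $\Theta_{\tilde\pi}$ in the distribution $\int_{C_i}$ is $d(\pi)\omega_\pi$. Fact \ref{transfer}, \eqref{Plancherel} and (H4) give a second expression for it:
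\[
d(\pi)\omega_\pi=|S|^{-1}\sum_{s_i}\deg(\varphi_{s_i})\tr\tilde\rho(s_i).
\]
By \eqref{ratio} and Schur's lemma, it follows that
\[
\int_{C_i}V(b,y)\,db=\deg(\varphi_L)^{-1}\sum_{s_i}\deg(\varphi_{s_i})\,V(1,s_iy)
\]
on $\pi\boxtimes\rho_\pi$. If $\pi$ is not $\theta_i$-stable, both sides vanish there.

Write $s=y_1y_2$ with $y_i\in S\theta_i$, and apply this formula twice. By \eqref{ratio}, $\Tr V(1,x)$ equals $\deg(\varphi_L)$ for $x=1$ and $0$ for other $x\in S$. Theorem \ref{trace} now gives the stated sum, taken over $s_1y_1s_2y_2=1$. Replace $s_2$ by $y_1s_2y_1^{-1}$. This does not change $\deg(\varphi_{s_2})=\Theta^{s_2}\langle\theta_2\rangle$, because the two twisted characters are conjugate under $G\rtimes\Gamma$.
\end{proof}

We need a similar formula for the groups that arise in the stabilization. Let $\bH$ be quasi-split, with $\bH(E)$ of compact center. Let $\cH$ be a split extension of $\W_F$ by $\widehat H$ inducing the Galois action of $\bH$. Choose an adapted $z$-extension $\widetilde\bH$ and an embedding $\cH\to{}^L\widetilde H$; these determine a character $\lambda$ of $\bZ(F)$ \cite[\S2.2]{KS}. Parameters with values in $\cH$ are the same as parameters of $\widetilde\bH$ with character $\lambda$ on $\bZ(F)$, and the groups $\overline S$ agree. We compute $\deg$ on $\bH$, centralizers in $\widehat H$, and $\gamma$ on $\widehat{\mathfrak h}$. Then \eqref{degree} holds.

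\begin{lemma}\label{Hformula}
For a supercuspidal parameter $\chi:\W_E\to\cH$, the integral \eqref{I} for $\bH$ satisfies
\[
|H^1(F,\bH)|\cdot I(S\Theta_\chi)=\sum_{\chi'}\frac{r(\chi')^2\gamma(\chi')^2}{r(\chi)\gamma(\chi)},
\]
where $\chi':\W_F\to\cH$ runs over the extensions of $\chi$.
\end{lemma}
\begin{proof}
For $\theta$-stable $\pi\in\Pi_\chi$, let $\omega_\pi$ be the scalar by which $\delta_2$ acts on $\tilde\pi$. For other $\pi$, Theorem \ref{trace} applied to $\pi\oplus\pi^\theta$ gives $I(\Theta_\pi)=0$. So, by Theorem \ref{trace}, Fact \ref{germ} and \eqref{ratio},
\[
I(S\Theta_\chi)=\frac{|\overline S_\chi|}{\deg(\chi)}\sum_\pi d(\pi)\omega_\pi\Theta_{\tilde\pi}\langle\theta\rangle .
\]
By Fact \ref{transfer}, \eqref{Plancherel} and (H4)(i),
\[
\sum_\pi d(\pi)\omega_\pi\Theta_{\tilde\pi}=\sum_{[\chi']}\frac{\deg(\chi')}{|\overline S_{\chi'}|}\,S\Theta_{\chi'}\circ\cN,
\]
where $[\chi']$ runs over $S_\chi$-conjugacy classes. Apply $\langle\theta\rangle$ and use \eqref{degree}. The class $[\chi']$ has $|S_\chi|/|S_{\chi'}|$ elements, and $|H^1(F,\bH)|=|Z(\widehat H)^{\Gamma_F}|$.
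\end{proof}

\section{The Conjecture and the Main Theorem}\label{mainsection}
\subsection{Three relations for the defect}
Let $\widehat G^\natural$ be the dual group of $\bG/\bA$. We have $|\cS_\varphi^\natural|=|\overline S_\varphi|\,|Z(\widehat G^\natural)^{\Gamma_F}|$. So, by \eqref{ratio} and the Steinberg case, the conjecture \eqref{HII} for a supercuspidal parameter is equivalent to
\[
r(\varphi)=1 .
\]
In this subsection $\bG$ is simply connected and $\varphi$ is supercuspidal, so that $\deg(\varphi)=r(\varphi)\gamma(\varphi)$.

\begin{proposition}[Biquadratic relation]\label{V4}
Let $L/F$ be biquadratic, and suppose that $\varphi_L$ is discrete. Then
\[
\sum_{\varphi'}\frac{\deg(\varphi')^2}{\deg(\varphi_{E_3})}=\sum_{\varphi'}\frac{\deg(\varphi'_{E_1})\deg(\varphi'_{E_2})}{\deg(\varphi_L)},
\]
where $\varphi'$ runs over the extensions of $\varphi_{E_3}$ to $\W_F$.
\end{proposition}
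\begin{proof}
Apply Corollary \ref{match} to $S\Theta_{\varphi_{E_3}}$, and evaluate both sides by Proposition \ref{spectral}. In case (b), the pairs of involutions with $s_1s_2=\theta_1\theta_2$ are the splittings of $S\rtimes\Gamma\to\Gamma$ which fix $\theta_1\theta_2$. These are the extensions of $\varphi_{E_3}$.
\end{proof}

\begin{proposition}[Descent to a twisted Levi subgroup]\label{Levi}
Suppose that $\varphi_E$ is not discrete for some quadratic $E/F$. Then $\varphi$ factors through $\xi_P$ for some $\bP\ne\bG_E$ as in \S\ref{opposite}. The defect $r(\varphi)$ is a weighted average of the defects $r(\chi)$ of the parameters $\chi$ of $\bM$ with $\xi_P\circ\chi\simeq\varphi$.
\end{proposition}
\begin{proof}
\emph{Step 1: the subgroup.} Let $\mathfrak s=\operatorname{Lie}S_{\varphi_E}\ne0$. As $\varphi$ is discrete, $\W_F$ acts on $\mathfrak s$ by $\eta$. So $\mathfrak s$ is abelian, and its centralizer $\widehat M$ is a proper Levi subgroup. The group $\widehat M\varphi(\W_F)$ defines a quasi-split group $\bM$ with anisotropic center. An admissible embedding of its maximally split maximal torus realizes $\bM$ in $\bG$. A cocharacter of $S_{\varphi_E}^\circ$ in general position defines $\bP$.

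The image of $\xi_P$ is the group of elements of ${}^LG$ acting on $\mathfrak s$ by $\eta$. So every discrete $\varphi'$ with $\varphi'_E\simeq\varphi_E$ factors through $\xi_P$. Let $\Phi$ be the set of classes of these $\varphi'$, and $\Phi_M$ its preimage under $\xi_P$.

Let $\Sigma$ be the finite set of supercuspidals of $M$ whose parameter is $\widehat G$-conjugate to $\varphi_E$. There are no $\W_E$-invariants in $\widehat{\mathfrak n}$, and $\hg/\widehat{\mathfrak m}$ is induced from $\widehat{\mathfrak n}$. So, by (H2), the members of $\Sigma$ are good and have a common value $\mu$, and
\begin{equation}\label{gammaLevi}
\gamma(\xi_P\circ\chi)=\mu^{1/2}\gamma(\chi)\qquad(\chi\in\Phi_M).
\end{equation}
Let $\cV$ be the span of their twisted characters. Put $\Xi_\chi=\omega_P\cdot S\Theta_\chi\circ\cN\in\cV$ and
\[
\Psi_G=\sum_{\varphi'\in\Phi}\frac{r(\varphi')\gamma(\varphi')}{|S_{\varphi'}|}S\Theta_{\varphi'}\circ\cN,\qquad\Psi_M=\sum_{\chi\in\Phi_M}\frac{r(\chi)\gamma(\chi)}{|S_\chi|}\Xi_\chi .
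\]
By (H5), $\Psi_G=\Ind\Xi$ for some $\Xi\in\cV$.

\emph{Step 2: comparison of atoms.} We claim that
\begin{equation}\label{atoms}
\Psi_M=\mu^{-1/2}\sum_{n\in W(M)}n\Xi .
\end{equation}
Choose an element $z$ of the Bernstein center of $G$ which is nonzero on $\Sigma$. On the inertial classes of $\Sigma$, we require it to vanish at all $\sigma$ that are not good, to such an order that it clears the poles in Lemma \ref{asymptotics}(2). Let $h_0$ lie in the blocks of $\Sigma$, and let $h$ be a deep $\Lambda$-translate of $zh_0$. By Fact \ref{transfer}, \eqref{Plancherel} and Lemma \ref{asymptotics}(1),
\begin{equation}\label{beforelimit}
v^{-1}\int_{C_M}h=\int(S\Theta_{\varphi'}\circ\cN)(\iota(h))\,d\nu(\varphi').
\end{equation}
As $U$ is fixed, $\varphi'$ stays in a set of finite measure.

A tempered $\pi$ contributes only if its cuspidal support $\sigma$ is good. It then embeds in $i_Q^G\sigma$ for every $Q$ with Levi factor $M$, so $\sigma$ is unitary by Casselman's criterion. The groups $\overline S$ have bounded order. So, by (H4)(i) and Lemma \ref{asymptotics}(2), the integrand is a sum of boundedly many terms, each $O(\max_n\|(n\sigma)(h_0)\|)$. These bounds are uniform under further positive translation of $h$.

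Average \eqref{beforelimit} over translations by growing boxes in the positive cone of $\Lambda$. The left side does not change. On the right, a term tends to zero unless $\sigma$ is trivial on $\Lambda$, and this leaves finitely many $\varphi'$. By dominated convergence only atoms of $\nu$ survive.

Expand the left side by \eqref{omegaP}, Fact \ref{transfer} and \eqref{Plancherel} for $\bM$. Only discrete parameters contribute, since $h$ is supercuspidal. Both sides now depend on $\sigma(h_0)$ for finitely many $\sigma$, and these operators can be prescribed independently. Take them to be zero outside $\Sigma$. We obtain $v^{-1}\Psi_M(h)=\Psi_G(\iota(h))$, and Lemma \ref{asymptotics}(3) gives \eqref{atoms}.

\emph{Step 3: phases.} Applying $\Ind$ to \eqref{atoms} gives
\begin{equation}\label{induced}
\Psi_G=|W(M)|^{-1}\mu^{1/2}\Ind\Psi_M .
\end{equation}
Since $H^1(E,\bM)=1$, every elliptic strongly regular stable class of $\bM(F)$ is a norm \cite[\S2.5]{Lab}. If its centralizer is $\bT$, it is the norm of $|H^1(F,\bT)|$ twisted classes. So $\cN$ preserves elliptic inner products of stable functions, up to a positive constant. The $\Xi_\chi$ are therefore orthogonal and of nonzero norm. In the same way, the $S\Theta_{\varphi'}\circ\cN$ are linearly independent.

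Let $\operatorname{av}$ denote averaging over $W(M)$. By Lemma \ref{asymptotics}(3), $\Ind\Xi_\chi$ determines $\operatorname{av}\Xi_\chi$. If $\chi$ and $\chi'$ both map to $\varphi$, then (H5) gives $\operatorname{av}\Xi_{\chi'}=\zeta\operatorname{av}\Xi_\chi$ with $|\zeta|=1$. By \eqref{atoms}, $\Psi_M$ is $W(M)$-invariant, so $(\operatorname{av}\Xi_\chi,\Psi_M)=(\Xi_\chi,\Psi_M)>0$. The same holds for $\chi'$, and so $\zeta=1$. Now \eqref{induced} and \eqref{gammaLevi} give
\[
\frac{r(\varphi)}{|S_\varphi|}=\frac1{|W(M)|}\sum_{\chi\mapsto\varphi}\frac{r(\chi)}{|S_\chi|}.
\]
The $\chi$ above $\varphi$ form one orbit under $N_{\widehat G}(\mathfrak s)/\widehat M\simeq W(M)$, with stabilizer $S_\varphi/S_\chi$. So the weights sum to one.
\end{proof}

\begin{proposition}[Stabilization]\label{stab}
Let $E/F$ be the unramified quadratic extension. Suppose that $\varphi_E$ is discrete, and let $\kappa\in S=S_{\varphi_E}$ and $\widehat H=Z_{\widehat G}(\kappa)^\circ$. Then
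\[
I(\Theta^\kappa)=\sum_{s}\frac{r(\chi_s)^2\gamma(\chi_s)^2}{r(\chi_{s,E})\gamma(\chi_{s,E})}.
\]
Here $s$ runs over the involutions in $S\theta$ which invert $\kappa$, and $\chi_s$ is $\varphi_s$ regarded as a parameter with values in $\widehat H\varphi_s(\W_F)$.
\end{proposition}
\begin{proof}
Place $\kappa$ in $\widehat T_0$, and let $W_H\subset W$ be the Weyl group of $\widehat H$. Insert (H3) over $E$ into \eqref{I}, noting that $|D_G(t)|_E^{1/2}=|D_G(t)|$. This gives
\begin{equation}\label{prestab}
I(\Theta^\kappa)=\frac1{|W_H|}\sum_w\frac1{\vol\bT_w(F)}\int_{\bT_w^-(F)}|D_H(t)|\,S\Theta_{\tilde\varphi_E}(\tilde t)\sum_j\Delta(\tilde t,j(t))\,dt .
\end{equation}
Here $\bT=\bT_w$ is anisotropic, the restriction of $w$ to $\Gamma_E$ defines the $E$-structure of the endoscopic group modulo $W_H$, and $j$ runs over the classes of admissible $F$-embeddings $\bT\to\bG$.

We compute $\Delta$ using $j$ as the admissible embedding. Choose $a$-data and $\chi$-data for $\bT$ over $F$. Over $E$ use the same $a$-data, and the $\chi$-data composed with norms.

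The splitting invariant over $E$ is the restriction of the one over $F$, which runs through $H^1(F,\bT)$ as $j$ varies. Restriction is dual to corestriction. So $\sum_j\Delta_I=0$ unless $\Gamma_F\smallsetminus\Gamma_E$ inverts $\kappa\in\widehat T$, and in that case $\Delta_I=1$ for all $j$.

Modulo $W_H$, the surviving $w$ correspond to the subgroups $\cH\subset{}^LG$ which map onto $\W_F$, contain $\widehat H\varphi(\W_E)$ with index two, and act on $\kappa$ through $\eta$. Each $\cH$ defines a quasi-split $F$-form $\bH$ of the endoscopic group. The product $\Delta\cdot S\Theta$ does not depend on the $z$-pair. For the terms belonging to $\cH$, we use the $z$-pair of Lemma \ref{Hformula}, and a lift with $\tilde t\theta(\tilde t)=1$. We claim that
\begin{equation}\label{factor}
\Delta(\tilde t,j(t))=e_H(t).
\end{equation}
Granting this, the part of \eqref{prestab} belonging to $\cH$ is $|H^1(F,\bH)|\cdot I(S\Theta_{\tilde\varphi_E})$. Lemma \ref{Hformula} then finishes the proof.

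It remains to compute $\Delta_{III}$, $\Delta_{II}$ and the $\varepsilon$-factor (\cite[\S3]{LS}, \cite[\S5.3]{KS}).

The $L$-embeddings of tori for our $\chi$-data over $E$ are the restrictions of those over $F$ \cite[\S4]{Schwein}. So the character defining $\Delta_{III}$ factors through the norm from $E$ to $F$, and $\Delta_{III}=1$.

Next, with $\alpha$ running over the $\Gamma_F$-orbits of roots outside $\bH$,
\[
\Delta_{II}=\prod_\alpha\chi_\alpha\bigl(a_\alpha^{-2}N(\alpha(t)-1)\bigr),
\]
where $N$ is the norm from $E\otimes_FF_\alpha$ to $F_\alpha$. Since $N\alpha(t)=1$, the factors of $\alpha$ and $-\alpha$ cancel when $\alpha$ is asymmetric.

Let $\alpha$ be symmetric, and let $\tau$ generate $\Gal(F_\alpha/F_{\pm\alpha})$. Write $E=F(\sqrt u)$ and $\alpha(t)=x/\theta(x)$. Then $n=x\tau(x)$ lies in $F_{\pm\alpha}^\times$ and represents $n_\alpha(t)$. The element $y=(x-\theta x)/\sqrt u$ of $F_\alpha$ satisfies $\tau(y)=-ny/Nx$. Hence
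\[
N(\alpha(t)-1)=-uy^2/Nx=u\,y\tau(y)/n .
\]
As $a_\alpha^2=-a_\alpha\tau(a_\alpha)$, the factor of $\alpha$ is $\eta_\alpha(-u)\eta_\alpha(n)$. By \eqref{sign}, the product of the $\eta_\alpha(n)$ is $e_G(t)e_H(t)=e_H(t)$.

The product of the characters $\eta_\alpha|_{F^\times}$ over all symmetric orbits of a root system is the character $\sigma\mapsto(-1)^{\#\{\alpha>0:\sigma\alpha<0\}}$. So $\prod_\alpha\eta_\alpha(-u)=\det Y(-u)$, where $Y=X^*(\bT_0)_\CC-X^*(\bT_0^H)_\CC$ and $\bT_0^H$ is the minimal Levi subgroup of $\bH$.

Finally, $Y$ is real of dimension zero. With $a(\cdot)$ the Artin conductor, the Whittaker normalizing factor is
\[
\varepsilon(\tfrac12,Y|_{\Gamma_E},\psi_E)=\varepsilon(\tfrac12,Y,\psi)\,\varepsilon(\tfrac12,Y\otimes\eta,\psi)=\det Y(-1)\,(-1)^{a(Y)}.
\]
By the symmetry of the Hilbert symbol, $\det Y(u)=(-1)^{a(\det Y)}$. By Serre's congruence \cite{Serre}, $a(\det Y)\equiv a(Y)\pmod2$. So this factor cancels $\det Y(-u)$, which proves \eqref{factor}.
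\end{proof}

\subsection{The Main Theorem}\label{final}
Let $p=2$. We consider pairs $(\varphi,K)$ such that
\begin{itemize}
\item $K/F$ is Galois, of degree a power of $2$ and of residue degree at most $2$;
\item $\varphi$ is a parameter of $\bG$ which is trivial on $\SL_2(\CC)$;
\item on $\hg_\der$, the group $\varphi(\W_K)$ acts trivially and $\varphi(\mathrm I_F)$ has no nonzero fixed vector.
\end{itemize}
We call such a pair \emph{admissible}. Its parameter is supercuspidal. The totally wild parameters are those for which $K/F$ can be taken totally ramified.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H5)}. If $(\varphi,K)$ is admissible, then $r(\varphi)=1$. That is, \eqref{HII} holds for every $\pi\in\Pi_\varphi$.
\end{theorem}
\begin{proof}
We use induction on the pair $(\dim\bG_\der,e(K/F))$, ordered lexicographically, over all base fields at once. We may assume that $\bG$ is simply connected and nontrivial. An automorphism of a nonzero semisimple Lie algebra has a nonzero fixed vector. So $\Gal(K/F)$ is not cyclic, and $K$ contains a biquadratic extension $L$ of $F$.

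\emph{Step 1: the case where $\varphi_L$ is not discrete.} The $\W_L$-invariants of $\hg$ contain a character of $\Gal(L/F)$. So $\varphi_E$ is not discrete for some quadratic $E\subset L$. The parameters $\chi$ of Proposition \ref{Levi} form admissible pairs with $K$, because $\widehat{\mathfrak m}_\der\subset\hg$. By induction $r(\chi)=1$, and so $r(\varphi)=1$. From now on we assume that $\varphi_L$ is discrete.

\emph{Step 2: unramified base change.} We prove the following for any admissible pair with the given values of $\dim\bG$ and $e(K/F)$. Let $E/F$ be the unramified quadratic extension. Suppose that $K$ contains a ramified quadratic extension $F_1$ such that $\varphi_{F_1E}$ is discrete. Then
\begin{equation}\label{square}
\deg(\varphi_E)=\deg(\varphi)^2 .
\end{equation}

Let $s$ run over the $m$ involutions in $S_{\varphi_E}\theta$, and put
\[
x_s=\deg(\varphi_s)/\deg(\varphi_E)^{1/2}.
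\]
Each pair $(\varphi_s,KE)$ is admissible. Let $F_2$ be the third quadratic subfield of $F_1E$. Since $KE/F_1E$ is totally ramified, the inertia group of $F_1E$ has no invariants in $\hg$. So the restrictions of $\varphi_s$ to $F_1$, $F_2$ and $F_1E$ form admissible pairs with $KE$, of ramification index $e(K/F)/2$. Their defects are $1$ by induction. By \eqref{gammaur}, every term on the right side of Proposition \ref{V4}, for $F_1E/F$ and $E_3=E$, equals $1$. Hence
\begin{equation}\label{second}
\sum_sx_s^2=m .
\end{equation}

Now let $\kappa\ne1$ lie in $S_{\varphi_E}$. As $\widehat G$ is adjoint, $\widehat H$ has smaller dimension. So all defects in Proposition \ref{stab} are $1$ by induction, and each term there equals $1$ by \eqref{gammaur}. Comparing with Proposition \ref{spectral}, we get
\[
\sum_{ss'\kappa=1}x_sx_{s'}=\#\{(s,s'):ss'\kappa=1\}.
\]
By \eqref{second} this also holds for $\kappa=1$. Summing over $\kappa$ gives $(\sum_sx_s)^2=m^2$. Together with \eqref{second}, this is the case of equality in the Cauchy--Schwarz inequality. So every $x_s$ is $1$, which proves \eqref{square}.

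\emph{Step 3: the case where $K/F$ is totally ramified.} Let $X$ be the finite set of extensions of $\varphi_L$ to $\W_F$. Each of them forms an admissible pair with $K$. For $i=1,2,3$, call the fibers of $\varphi'\mapsto\varphi'_{E_i}$ the \emph{$i$-lines} of $X$.

Let $F^{(k)}$ be the unramified extension of degree $2^k$. Since $\Gal(KF^{(k)}/F^{(k)})=\Gal(K/F)$, restriction identifies $X$ and its lines with their analogues over $F^{(k)}$. Step 2 applies over each $F^{(k)}$, with $F_1=E_1F^{(k)}$. So restriction to $F^{(k)}$ raises $\deg(\varphi')$ to the power $2^k$. By \eqref{gammaur} it does the same to $\gamma(\varphi')$.

Apply Proposition \ref{V4} to $LF^{(k)}/F^{(k)}$. By induction, the defects over the three quadratic extensions and over $LF^{(k)}$ are $1$. Using \eqref{gammaV4}, we obtain, for every line $l$ and every $k\ge0$,
\[
\sum_{\varphi'\in l}\deg(\varphi')^{2^{k+1}}=\sum_{\varphi'\in l}\gamma(\varphi')^{2^{k+1}}.
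\]
Letting $k\to\infty$ and cancelling the largest terms one at a time, we see that $a=\log\deg$ and $g=\log\gamma$ take the same values on $l$, with the same multiplicities.

It follows that $\sum_Xa^2=\sum_Xg^2$, and that $a-g$ has sum zero on every line. By \eqref{gammaV4}, $g=g_1+g_2+g_3$ with $g_i$ constant on $i$-lines. So $\sum_X(a-g)g=0$, and
\[
\sum_X(a-g)^2=\sum_Xa^2-\sum_Xg^2-2\sum_X(a-g)g=0 .
\]
Thus $r=1$ on $X$, and in particular $r(\varphi)=1$.

\emph{Step 4: the case of residue degree $2$.} We may choose $L$ from the start to contain the unramified quadratic extension $E$. Then Step 2 and \eqref{gammaur} give $r(\varphi)^2=r(\varphi_E)$. The extension $K/E$ is totally ramified, with the same ramification index. So $r(\varphi_E)=1$ by Steps 1 and 3.
\end{proof}

\section{An Application to $\mathrm E_8$}\label{E8}
Let $\bG$ be of type $\mathrm E_8$ over a $2$-adic field $F$, and let $\psi$ have conductor $0$. We keep the hypotheses of \S\ref{hyp}.

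The group $\widehat G$ contains a Jordan subgroup $J\simeq(\ZZ/2)^5$, whose centralizer $Q$ has order $2^{15}$ and center $J$. As a representation of $J$, the algebra $\hg$ is the sum of the $31$ nontrivial characters, each with multiplicity $8$; see \cite{CLSS}. Both $J$ and $Q$ are Galois groups of totally ramified extensions $K/F$ once $[F:\QQ_2]$ is large, because $\Gamma_F$ then has free pro-$2$ quotients of large rank. Each such $K$ gives a totally wild parameter $\varphi$, and Theorem \ref{main} gives the following formal degrees.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
$\varphi(\W_F)$ & $S_\varphi$ & $d(\pi)$ for $\pi\in\Pi_\varphi$\\
\hline
$J$ & $Q$ & $2^{-15}\dim\rho_\pi\cdot q^{4\delta(K/F)}$\\
$Q$ & $J$ & $2^{-5}q^{a(\Ad\circ\varphi)/2}$\\
\hline
\end{tabular}
\end{center}

Here $\delta(K/F)$ is the valuation of the discriminant; in the first row $a(\Ad\circ\varphi)=8\delta(K/F)$ by the conductor-discriminant formula. In both rows the image of wild inertia lies in no proper Levi subgroup of $\widehat G$. These packets are therefore not covered by the computations for tame supercuspidals in \cite{Schwein,Ohara}.

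\end{document}
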